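# The elastic Calderón problem on smooth Riemannian manifolds with data on one boundary patch

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every compact connected smooth Riemannian manifold with boundary, of dimension $n\ge2$, the elastic Dirichlet-to-Neumann map on an arbitrary open boundary patch determines both smooth Lamé coefficients. For $n\ge3$, data at one nonzero frequency also determine the density. No analyticity, smallness or geometric condition is assumed.

## 1. Introduction

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge2$ with nonempty smooth boundary. Let $\lambda,\mu,q\in C^\infty(M;\mathbb R)$ satisfy the strong ellipticity condition
$$\mu>0,\qquad \lambda+2\mu>0. \tag{1.1}$$
For a vector field $u$ put
$$\varepsilon(u)_{ij}=\tfrac12(\nabla_iu_j+\nabla_ju_i),\qquad \sigma(u)=\lambda(\operatorname{div}u)g+2\mu\,\varepsilon(u),\qquad Lu=\operatorname{div}\sigma(u)+qu .$$
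Static elasticity is the case $q=0$. Frequency $k$ and density $\rho$ correspond to $q=k^2\rho$.

Call $(\lambda,\mu,q)$ *admissible* if (1.1) holds and $0$ is not a Dirichlet eigenvalue of $L$. The second condition is needed to define the data, and is automatic if $q=0$ and $n\lambda+2\mu>0$. For a nonempty open set $\Gamma\subset\partial M$ and $f\in C_c^\infty(\Gamma;TM)$, set
$$\Lambda^\Gamma f=\sigma(u)\nu|_\Gamma,\qquad\text{where } Lu=0,\quad u|_{\partial M}=f .$$

**Theorem 1.** *Let $(\lambda_j,\mu_j,q_j)$, $j=1,2$, be admissible on $(M,g)$. If $n=2$, assume $q_1=q_2$. If $\Lambda_1^\Gamma=\Lambda_2^\Gamma$ for some nonempty open $\Gamma\subset\partial M$, then*
$$\lambda_1=\lambda_2,\qquad \mu_1=\mu_2,\qquad q_1=q_2\qquad\text{on }M .$$

### Previous results

* **Manifolds.** Tan and Liu [TL] proved that the static map determines the boundary jets of $\lambda,\mu$ when $\mu>0$ and $\lambda+\mu\ge0$. They deduced interior uniqueness when the manifold and the coefficients are real analytic.
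* **Euclidean domains, full data.** Imanuvilov and Yamamoto [IY2] proved uniqueness in the plane. In $\mathbb R^3$ it was proved for small $\nabla\mu$ in [NU1, ER], and for structured $\mu$ in [CJLT1]. OpenAI [O1] and, independently, Diao and Durdiev [DD] proved it for all smooth strongly convex coefficients in $\mathbb R^3$. Diao, Dong, Durdiev and Zhou [DDDZ] also recover the density at a fixed frequency, under finite smoothness.
* **Euclidean domains, partial data.** The results [IY1, IUY, DFS] need a priori restrictions, such as a constant or nearly constant $\mu$.

### What is new

Theorem 1 removes all analyticity from [TL]. For smooth coefficients it also extends the uniqueness theorems of [O1, DD, IY2] and the fixed-frequency theorem of [DDDZ]: the data are confined to an arbitrary patch, the metric and the dimension are arbitrary, and strong ellipticity suffices. To my knowledge, the one-patch statement is new even for domains in $\mathbb R^2$ and $\mathbb R^3$. As in [TL], the metric is given.

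### Method and credit

The overall scheme is to attach a cap, form a mixed Green kernel, continue it, and use it to transfer local solutions. It is due to OpenAI's work on the Laplace–Beltrami operator and on rank-two connection Laplacians in dimension $n\ge3$ [O2, O3]; see also [CJLT2]. Those theorems do not cover the Lamé system, whose principal part is not scalar, and we use none of their results.

There are two new ingredients.

1. We continue the kernel, with a polynomial bound at the diagonal, for arbitrary Laplace-type systems in every dimension $n\ge2$ (Theorem 2). In place of the angular estimate of [O2], we pass to a negatively curved conformal metric and use an energy identity for $\Delta_x-\Delta_y$, in the spirit of the Mukhometov–Pestov identities. The bound forces the transfer to be a differential operator.
2. We prove a rigidity theorem for differential operators that map solutions of one Lamé system to solutions of another (Proposition 7).

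## 2. Standard tools and the continuation theorem

A *Laplace-type system* for $g$ is an operator $P=g^{ij}\partial_i\partial_j\,\mathrm{Id}+P'$, where $P'$ has order one and smooth real matrix coefficients. We use standard elliptic theory and the following facts.

**(S1) Carleman estimate** [H, Ch. VIII]. Let $V$ be bounded and open, with $P$ and $\varphi$ smooth near $\overline V$. Call $\varphi$ a *weight* if on $\overline V$ we have $d\varphi\ne0$ and
$$\operatorname{Hess}\varphi(\xi,\xi)+\operatorname{Hess}\varphi(\nabla\varphi,\nabla\varphi)>0\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi| .$$
Then $\|e^{\tau\varphi}u\|_{L^2}\le C\|e^{\tau\varphi}Pu\|_{L^2}$ for $u\in C_c^\infty(V)$ and large $\tau$. The condition may be checked in any conformal metric. It holds for $\varphi=e^{m\psi}$ if $d\psi\neq0$ and $m$ is large.

**(S2) Unique continuation** [A, C]. On a connected open set, a solution of a Laplace-type system that vanishes on a nonempty open subset vanishes identically. The same holds for vector functions in the plane satisfying $|\bar\partial h|\le C|h|$.

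**(S3) Finite type** [S]. The same conclusion holds for a smooth linear first-order system whose symbol is injective at every nonzero *complex* covector. Indeed, after finitely many differentiations such a system expresses all derivatives of some order through lower ones, and uniqueness for ordinary differential equations applies.

Let $P,Q$ be Laplace-type systems of sizes $N_1,N_2$. A *bisolution* is a smooth function $F(x,y)$ with values in $\mathbb R^{N_1}\otimes\mathbb R^{N_2}$ such that $PF=QF=0$. Here $P$ acts on $x$ and the first factor, and $Q$ on $y$ and the second. Since $P+Q$ is of Laplace type on the product, (S2) applies to bisolutions.

A kernel is *tempered over* $V$ if on each compact subset of $V\times V$ it satisfies a bound $|F(x,y)|\le C|x-y|^{-m}$ for $x\ne y$.

**Theorem 2.** *Let $P,Q$ be Laplace-type systems for the same metric on an open set $O\subset\mathbb R^n$, $n\ge2$. Let $E\Subset O$ be an open ball and $p\in\partial E$. Let $F$ be a bisolution on*
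$$\big((O\times E)\cup(E\times O)\big)\setminus\mathrm{diag}$$
*that is tempered over $E$. Then there are a ball $U\ni p$ and a bisolution on $(U\times U)\setminus\mathrm{diag}$, tempered over $U$, that agrees with $F$ on their common domain.*

The common domain is connected, so it suffices to obtain agreement on a nonempty open subset of it. Section 3 constructs the extension and Section 4 proves the bound.

## 3. Continuation off the diagonal

### 3.1. A Hartogs lemma

The following is a weighted version of Ehrenpreis's proof of Hartogs' theorem [E].

**Lemma 3.** *Let $\varphi_1,\varphi_2$ be weights on $V,W$, and put $\ell=\varphi_1(x)+\varphi_2(y)$. Let $Z\subset V\times W$ be relatively closed, and let $F$ be a bisolution on its complement. Suppose that $a<a'<a''$, that $Z\cap\{\ell\ge a\}$ is compact, and that $\ell<a''$ on $Z$. Then some bisolution on $\{\ell>a'\}$ agrees with $F$ on $\{\ell>a''\}$.*

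*Proof.* Choose $\psi\in C_c^\infty(V\times W)$, supported in $\{\ell<a''\}$ and equal to $1$ near $Z\cap\{\ell\ge a\}$. Then $F_0=(1-\psi)F$ is smooth on $\{\ell>a\}$. Let $\chi(\ell)$ vanish for $\ell\le(a+a')/2$ and equal $1$ for $\ell\ge a'$. The functions
$$f=\chi(\ell)PF_0,\qquad h=\chi(\ell)QF_0,\qquad k=Qf-Ph$$
belong to $C_c^\infty(V\times W)$, and $\ell\le a'$ on $\operatorname{supp}k$.

By (S1), $P|_{C_c^\infty(V)}$ has a left inverse $R_\tau$ that is bounded on $L^2(V,e^{2\tau\varphi_1})$ uniformly in large $\tau$. To define it, project onto the closure of the range and invert. Let $S_\tau$ be the analogous left inverse for $Q$. Operators in different variables commute. Hence $f=S_\tau Qf=S_\tau Ph+S_\tau k$, and
$$R_{\tau'}f=S_\tau h+R_{\tau'}S_\tau k\qquad(\tau'=\tau,\ \tau+1).$$
It follows that $\|e^{\tau\ell}(R_{\tau'}f-S_\tau h)\|\le Ce^{\tau a'}$. As $\tau\to\infty$ through the integers, $R_\tau f$ and $S_\tau h$ therefore converge in $L^2_{\rm loc}(\{\ell>a'\})$ to a common limit $v$.

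The identities $QR_\tau f=h+R_\tau k$ and $PS_\tau h=f-S_\tau k$ give $Qv=h$ and $Pv=f$ on that set. Also $\|e^{\tau\ell}R_\tau f\|\le Ce^{\tau a''}$, so $v=0$ on $\{\ell>a''\}$. Thus $F_0-v$, which is smooth by ellipticity, is the required bisolution. ∎

### 3.2. Negatively curved metrics

After a linear change of coordinates, $g(p)$ is the identity and $E$ is an ellipsoid. For small $\delta$, $E$ contains a ball $B(c,\delta)$ with $p$ on its boundary. Put $t=|x|^2$ and use the coordinates $x\mapsto c+\delta x/|x|^2$ on $\{1/5\le t\le5\}$. In these coordinates $\delta^{-2}|x|^4g$ tends smoothly to the Euclidean metric as $\delta\to0$.

Fix a small $\delta$, interpolate this metric with the Euclidean one near the edges of the annulus, and multiply $P,Q$ by a positive function. We may then assume the following.

* The metric $g$ is defined on $\mathbb R^n$ and is Euclidean outside a compact set. Its sectional curvatures satisfy $K_g\le1$, and $\operatorname{Hess}_gt\ge g$.
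* $P,Q$ are of Laplace type for $g$ near the closure of $A=\{1/4<t<4\}$.
* $F$ is given on $((A\times E_0)\cup(E_0\times A))\setminus\mathrm{diag}$ and is tempered over $E_0=\{1<t<4\}$. Also $t(p)=1$.

For $b\in(1/2,1)$ and $s\ge1$, define $\theta=\theta_s(t)>0$ and a metric $g_s$ by
$$\frac\theta s-\frac1\theta=t-b,\qquad \omega=t+\theta,\qquad r=e^{-\omega},\qquad g_s=e^{2\omega}g .$$
We have $\partial_t\theta=s\theta^2/(s+\theta^2)$. Direct computation gives, uniformly in $s$,
$$\partial_t^2\theta\ge0,\qquad |\partial_t^j\theta|\le C\theta^{j+1}\quad(j=1,2,3), \tag{3.1}$$
$$\theta\ge s(t-b),\qquad \theta\le (b-t)^{-1}\ \text{ if }t<b,\qquad\theta\le5s\ \text{ if }t\le4, \tag{3.2}$$
$$0\le\partial_s\theta\le\frac\theta s,\qquad 0\le\partial_t\partial_s\theta=\frac{\theta^4(3s+\theta^2)}{(s+\theta^2)^3}\le3. \tag{3.3}$$
Since $\operatorname{Hess}_g\omega\ge g$, the curvature of $g_s$ on a plane $\pi$ satisfies
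$$K_{g_s}(\pi)=r^2\big(K_g(\pi)-\operatorname{tr}_\pi\operatorname{Hess}_g\omega-|d\omega|_g^2+|d\omega|_\pi|_g^2\big)\le-r^2. \tag{3.4}$$
So $(\mathbb R^n,g_s)$ is a Cartan–Hadamard manifold, and its distance $d=d_s(x,y)$ is smooth off the diagonal. In the product metric, the second variation formula reads
$$\operatorname{Hess}d(w,w)=\int_0^d\big(|\mathcal Y'|^2-K_{g_s}(\gamma',\mathcal Y)|\mathcal Y|^2\big). \tag{3.5}$$
Here $\gamma$ is the geodesic from $x$ to $y$, $w^\perp$ is the pair of components of $w=(w_x,w_y)$ normal to $\gamma$, and $\mathcal Y$ is the Jacobi field with end values $w^\perp$.

If $v\ne0$ and $dt(v)=0$, then
$$\operatorname{Hess}_{g_s}t(v,v)=\operatorname{Hess}_gt(v,v)+\langle d\omega,dt\rangle_g|v|_g^2>0 .$$
So every critical point of $t$ along a geodesic is a strict minimum. Consequently:

(∗) If $x\neq y$ and $t(x)\ge t(y)$, then $t$ increases along the geodesic from $y$ through $x$, from $x$ onward.

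### 3.3. The first extension

Let $Y=\{1/3<t<4\}$ and $D=\{1/3<t<1/2\}$. We show that, for some $\epsilon\in(0,1/4)$, $F$ extends as a bisolution to
$$\mathcal K=\big\{(x,y)\in Y^2\setminus\mathrm{diag}:\ t_{\max}>1,\ \text{ or }\ t_{\min}<\tfrac12\text{ and }t_{\max}>1-\epsilon\big\},$$
where $t_{\max},t_{\min}$ are the larger and smaller of $t(x),t(y)$.

Fix $y_0$ with $t(y_0)=1$. Let $\mathcal G$ be the set of $x\in A\setminus\{y_0\}$ for which $F$ extends from $B\times(W\cap E_0)$ to $B\times W$, for some small disjoint balls $B\ni x$ and $W\ni y_0$. This set is open and contains $E_0$. By unique continuation in $y$, the extensions patch over any compact subset of $\mathcal G$, with a common $W$.

We claim that if $\overline B(x_1,\rho)\subset\mathcal G$ and $\overline B(x_1,4\rho)\subset A\setminus\{y_0\}$, then $B(x_1,2\rho)\subset\mathcal G$. Take $V=\{\rho/2<|x-x_1|<4\rho\}$, a small ball $W\ni y_0$, and
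$$Z=\{|x-x_1|\ge\rho,\ t(y)\le1\}.$$
With $\beta(\rho)=e^{-m\rho^2}$ and $m$ large, use the weights
$$\varphi_1=\beta(|x-x_1|),\qquad\varphi_2=m'\big(e^{m(t(y)-1-|y-y_0|^2)}-1\big).$$
For large $m'$, Lemma 3 applies with $a=\beta(3\rho)$, $a'=\beta(5\rho/2)$ and $a''=\beta(3\rho/4)$. After shrinking $W$, it gives a bisolution on $\{\rho/2<|x-x_1|<2\rho\}\times W$ that agrees with the previous extension for $|x-x_1|<2\rho/3$. By unique continuation in $x$, it agrees with $F$ for $y\in E_0$. This proves the claim.

The claim shows that $\mathcal G$ is closed in the connected set $A\setminus\{y_0\}$, so $\overline D\subset\mathcal G$. Now use compactness of $\overline D\times\{t=1\}$, and patch by unique continuation along radial segments in $y$. This extends $F$ to $D\times\{1-\epsilon<t<4\}$. Exchanging the variables gives the extension to $\mathcal K$.

### 3.4. Shrinking the tubes

Take $b=b_0:=1-\epsilon/2$. By (3.2) there is $R_0$ such that $d_s<R_0$ on $\{t\le1-\epsilon\}^2$ for all $s$. Fix $s$. The set
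$$\mathcal C=\{z\in Y^2:d(z)\ge R_0\}\setminus\mathcal K=\{\tfrac12\le t(x),t(y)\le1,\ d\ge R_0\}$$
is compact. For $R\ge R_0$ put $\Omega_R=Y^2\cap\{d>R\}$. Call $R$ *good* if some bisolution on $\Omega_R$ agrees with $F$ on $\Omega_R\cap\mathcal K$. Large $R$ are good.

An *outward path* from $(x,y)$ moves a point with the larger value of $t$ away from the other point, at unit speed along their geodesic. Along it $d$ increases at unit rate. By (∗), the path enters $\mathcal K$ before leaving $Y^2$, and once in $\mathcal K$ it stays there until it leaves $Y^2$. The extension to $\Omega_R$ is therefore unique. Hence the infimum $R_*$ of the good numbers is good.

Suppose $R_*>R_0$, and let $z_0=(x_0,y_0)\in\mathcal C$ satisfy $d(z_0)=R_*$. Use $g_s$-normal coordinates centred at $x_0$ and $y_0$. Let $e_1=\nabla_xd$ and $e_2=\nabla_yd$ at $z_0$. By (3.4) and (3.5), for some $c>0$,
$$d-R_*\ge e_1\cdot x+e_2\cdot y+3c(|x^\perp|^2+|y^\perp|^2)-C|z|^3 .$$
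The functions
$$\varphi_1=e_1\cdot x+2c|x^\perp|^2-c(e_1\cdot x)^2,\qquad \varphi_2=e_2\cdot y+2c|y^\perp|^2-c(e_2\cdot y)^2$$
are weights on small balls. On $Z=\{d\le R_*\}$ they satisfy $\ell\le-\frac c2|z|^2$.

Choose $a<a'<0$ close to $0$. Next choose a neighbourhood $\mathcal N\subset\{\ell>a'\}$ of $z_0$ with $\mathcal N\cap\Omega_{R_*}$ connected. Finally choose $a''>0$ so small that $\mathcal N$ meets $\{\ell>a''\}$. Lemma 3 and (S2) extend our bisolution from $\mathcal N\cap\Omega_{R_*}$ to $\mathcal N$.

Cover $\mathcal C\cap\{d=R_*\}$ by finitely many product-metric balls $B(z_i,\rho_i)$ such that these extensions exist on $B(z_i,2\rho_i)\subset Y^2$. Take $R<R_*$ so close to $R_*$ that $R_*-R<\min\rho_i$ and that $\Omega_R$ is covered by $\Omega_{R_*}$, $\mathcal K$ and the balls $B(z_i,\rho_i)$.

Any two of the corresponding bisolutions agree near a common point $z\in\Omega_R$. This is clear if $z\in\Omega_{R_*}$. Otherwise an outward path of length at most $R_*-R$ leads from $z$ into $\Omega_{R_*}$ within the domains of both, and (S2) applies. So $R$ is good, a contradiction.

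Thus $R_0$ is good for every $s$. The sets $\{d_s>R_0\}$ increase with $s$, and the extensions are compatible by uniqueness. By (3.2), $d_s(x,y)\to\infty$ for distinct points of $Y_0=\{b_0<t<4\}$. We have therefore extended $F$ to $Y_0^2\setminus\mathrm{diag}$.

## 4. The polynomial bound

Now fix $b\in(b_0,1)$ and use the corresponding metrics $g_s$. Let $\eta>0$ be small, with $b-3\eta>b_0$, and let $s\ge s_0=\eta^{-2}$. In this section norms, derivatives and volumes refer to $g_s$ or $g_s\oplus g_s$. Constants are independent of $s$, and $o(1)$ denotes a quantity that tends to $0$ with $\eta$, uniformly in $s$.

### 4.1. Geometry of the shell

On $\{b-3\eta\le t\le7/2\}$ the definition of $\theta$ gives $\theta\ge1/(4\eta)$. So $r\theta^k=o(1)$ there for every $k$. By (3.1),
$$|\nabla t|\le Cr,\qquad|\nabla\omega|\le Cr\theta^2,\qquad|\mathrm{Rm}|\le Cr^2\theta^4,\qquad|\nabla\mathrm{Rm}|\le Cr^3\theta^6 .$$
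Consider the compact shell
$$\mathcal S=\{(x,y):\ b-2\eta\le t(x)\le3,\ \ 1\le d(x,y)\le3\}.$$
For small $\eta$, on the ball of radius $4$ about such an $x$, the function $t$ differs from $t(x)$ by less than $\eta/2$, and $r$ is comparable to $r(x)$. On $\mathcal S$ we write $r=r(x)$. Put
$$J=\mathrm{Id}\oplus(-\mathrm{Id}),\qquad X=J\nabla d,\qquad\Box=\Delta_x-\Delta_y,\qquad\Delta=\Delta_x+\Delta_y .$$
Then $|\nabla d|^2=2$, $Xd=0$ and $\operatorname{div}X=\Box d$. On $\mathcal S$,
$$|\operatorname{Hess}d|\le C,\qquad\operatorname{Hess}d(w,w)\ge cr^2|w^\perp|^2,\qquad|\Box d|=o(1)\,r^2. \tag{4.1}$$

The first two statements follow from (3.4) and (3.5). For the third, in a parallel frame a Jacobi field with bounded end values differs from its affine interpolant by $O(\sup|\mathrm{Rm}|)$ in $C^1$. The cross term in $\int|\mathcal Y'|^2$ integrates to zero, so (3.5) gives
$$\Delta_yd=\frac{n-1}d-\int_0^d(l/d)^2\operatorname{Ric}(\gamma',\gamma')\,dl+O(\sup|\mathrm{Rm}|^2).$$
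The formula for $\Delta_xd$ has $(1-l/d)^2$ in place of $(l/d)^2$. These two functions have the same integral. Hence $\Box d=O(\sup|\nabla\mathrm{Rm}|+\sup|\mathrm{Rm}|^2)=o(1)r^2$.

### 4.2. The energy estimate

**Lemma 4.** *For small $\eta$ and large $N$, every smooth vector function $u$ on $\{d\ge1\}$ with support in $\mathcal S$ satisfies*
$$\int e^{2Nd}\big(|Xu|^2+r^2|\nabla u|^2+N^2r^2|u|^2\big)\le\frac CN\int e^{2Nd}\big(|\Box u|^2+r^2|\Delta u|^2\big).$$
*The constant is independent of $N,\eta,s$. No boundary condition is imposed at $d=1$.*

*Proof.* We may assume that $u$ is scalar. Put $I=\int e^{2Nd}r^2(|\nabla u|^2+N^2u^2)$. Write $\partial_\nu$ and $\nabla_T$ for the derivatives normal and tangent to the level sets of $d$. Then $|\nabla_Tu|^2=|(\nabla u)^\perp|^2+\frac12|Xu|^2$.

*Tangential derivatives.* Let $v=e^{Nd}u$. Since $Xd=0$,
$$\Box v=e^{Nd}\Box u+2NXv+N(\Box d)v .$$
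Since $J$ is parallel,
$$\operatorname{div}\Big((Xv)J\nabla v-\tfrac12\langle J\nabla v,\nabla v\rangle X\Big)=(Xv)\Box v+\operatorname{Hess}d(J\nabla v,J\nabla v)-\tfrac12(\Box d)\langle J\nabla v,\nabla v\rangle .$$
The outward flux through $\{d=1\}$ is $-2^{-1/2}\int_{d=1}|Xv|^2\le0$. Integrating, and using Cauchy's inequality, we get
$$\int\Big(\operatorname{Hess}d(J\nabla v,J\nabla v)+N|Xv|^2\Big)\le\int\Big(\frac{e^{2Nd}|\Box u|^2}{2N}+\frac N2|\Box d|^2v^2+\frac12|\Box d||\nabla v|^2\Big).$$
By (4.1), this yields
$$\int e^{2Nd}\big(|Xu|^2+r^2|\nabla_Tu|^2\big)\le\frac CN\int e^{2Nd}|\Box u|^2+o(1)I. \tag{4.2}$$

*The normal derivative.* The vector field $\mathcal Z=r^2(2N)^{-1}(e^{2Nd}-e^{2N})\nabla d$ vanishes at $d=1$, and
$$\nabla\mathcal Z=r^2e^{2Nd}\big(\nabla d\otimes\nabla d+O(1/N)\big).$$
Integrate the Rellich identity
$$\operatorname{div}\big((\mathcal Zu)\nabla u-\tfrac12|\nabla u|^2\mathcal Z\big)=(\mathcal Zu)\Delta u+\langle\nabla_{\nabla u}\mathcal Z,\nabla u\rangle-\tfrac12(\operatorname{div}\mathcal Z)|\nabla u|^2 .$$
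The leading term on the right is $r^2e^{2Nd}(|\partial_\nu u|^2-|\nabla_Tu|^2)$. Therefore
$$\int e^{2Nd}r^2|\partial_\nu u|^2\le\int e^{2Nd}r^2|\nabla_Tu|^2+\frac CN\int e^{2Nd}r^2|\Delta u|^2+\frac CNI. \tag{4.3}$$

*The function itself.* The field $r^2e^{2Nd}u^2\nabla d$ has nonpositive outward flux. Hence
$$(4N-C)\int e^{2Nd}r^2u^2\le C\int e^{2Nd}r^2|u||\nabla u|,$$
and so $I\le C\int e^{2Nd}r^2|\nabla u|^2$. Combine this with (4.2) and (4.3), and absorb $(o(1)+C/N)I$. ∎

### 4.3. Iteration

Put $H=H_s=(r(x)r(y))^{(n-2)/2}F$. With $\kappa=(n-2)/2$, the conformal change formula is
$$\Delta_{g_s}(r^\kappa f)=r^{\kappa+2}\big(\Delta_gf-r^{\kappa}(\Delta_gr^{-\kappa})f\big).$$
Together with $PF=QF=0$, (3.1) and $r\theta^4\le1$, it gives
$$|\Delta_xH|+|\Delta_yH|\le Cr(|\nabla H|+|H|)\quad\text{on }\mathcal S. \tag{4.4}$$
Define
$$e_s=|XH|^2+r^2|\nabla H|^2+r^2|H|^2,\qquad \mathcal M(s)=\int_{b-\eta\le t(x)\le2,\ \ 2\le d_s\le3}e_s .$$

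Let $\chi_0$ be supported in $(b-2\eta,3)$ and equal to $1$ on $[b-\eta,2]$. Let $\chi_1$ equal $1$ on $[1,2]$ and vanish near $[3,\infty)$. Apply Lemma 4 to $u=\chi_0(t(x))\chi_1(d)H$. Fix $\eta$ small, and fix $N$ large enough to absorb the terms $Cr(|\nabla u|+|u|)$ arising from (4.4). From now on constants may depend on $\eta$ and $N$.

Since $[\Box,\chi_1]H=\chi_1'(2XH+(\Box d)H)$, the squared errors caused by $\chi_1$ are bounded by $Ce_s$ on $\{2\le d\le3\}$. Apart from $C\mathcal M(s)$, all errors are therefore bounded by $C\int(|\nabla H|^2+|H|^2)$ over two parts of $\mathcal S$.

* Where $t(x)\le b-\eta$, the metrics are uniformly bounded by (3.2). So $(x,y)$ stays in a fixed compact subset of $Y_0^2\setminus\mathrm{diag}$, and the integral is bounded.
* Where $t(x)\ge2$, both points stay in a compact subset of $E_0$, and $|x-y|\ge ce^{-5s}$. Since $F$ is tempered over $E_0$, interior estimates bound the integral by $Ce^{Cs}$.

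Thus
$$\int_{b-\eta\le t(x)\le2,\ \ 1\le d_s\le3}e_s\le C\mathcal M(s)+Ce^{Cs}. \tag{4.5}$$

Let $s\le s'\le s+1/10$ and $\psi=\omega_{s'}-\omega_s$. By (3.2) and (3.3), $0\le\psi\le1/2$ and $|\nabla\psi|\le Cr$ on $\{t\le4\}$. So the domain of $\mathcal M(s')$ lies in the domain of the integral in (4.5), and the two volume forms are comparable.

We also have $e_{s'}\le Ce_s$ on that domain. Indeed, the $g_{s'}$-geodesic from $x$ to $y$ has $g_s$-length at most $3$ and $g_s$-geodesic curvature at most $Cr$. Let $\alpha$ be its angle with the radial direction from $x$. Convexity of $d_s(x,\cdot)$ gives $(\cos\alpha)'\ge-Cr\sin\alpha$, so $\alpha=O(r)$. The same holds with $x$ and $y$ exchanged. Hence
$$X_{s'}=e^{-\psi(x)}X_s+O(r).$$
Moreover, $H_{s'}$ is $H_s$ times a bounded function with gradient $O(r)$. These two facts give $e_{s'}\le Ce_s$.

It follows that $\mathcal M(s')\le C\mathcal M(s)+Ce^{Cs}$. Since $\mathcal M(s_0)<\infty$, iteration gives
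$$\mathcal M(s)\le Ce^{Cs}\qquad(s\ge s_0).$$

Finally, let $x\ne y$ be close enough to $p$ that $(1+b)/2\le t(x)\le3/2$ and $d_{s_0}(x,y)<5/2$. Choose $s$ with $d_s(x,y)=5/2$. The ball of radius $1/4$ about $(x,y)$ lies in the domain of $\mathcal M(s)$, and it contains a Euclidean ball of radius $cr$. The interior estimate for $P+Q$ on that ball, together with (3.2), gives
$$|F(x,y)|\le Cr^{-C}\mathcal M(s)^{1/2}\le Ce^{Cs},\qquad |x-y|\le Cr\le Ce^{-s(1-b)/2}.$$
Hence $|F(x,y)|\le C|x-y|^{-m}$ for some $m$. Theorem 2 is proved. ∎

## 5. Local facts about the Lamé system

### 5.1. Adjoining the divergence

This reduction goes back to Weck [W]. With $\Delta_B=\nabla^k\nabla_k$,
$$Lu=\mu\Delta_Bu+(\lambda+\mu)\nabla\operatorname{div}u+\mu\operatorname{Ric}u+(\operatorname{div}u)\nabla\lambda+2\varepsilon(u)\nabla\mu+qu .$$
Modulo terms of first order in $(u,\operatorname{div}u)$, the divergence of this expression is $(\lambda+2\mu)\Delta\operatorname{div}u+2\langle\nabla\mu,\Delta_Bu\rangle$. So there is a first-order operator $\mathcal R$ with
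$$\operatorname{div}Lu-2\langle\nabla\log\mu,Lu\rangle=(\lambda+2\mu)\Delta\operatorname{div}u+\mathcal R(u,\operatorname{div}u).$$
For a vector field $u$ and an independent function $h$, define
$$P(u,h)=\Big(\mu^{-1}\big[Lu+(\lambda+\mu)\nabla(h-\operatorname{div}u)\big],\ \ \Delta h+(\lambda+2\mu)^{-1}\mathcal R(u,h)\Big).$$
In coordinates this is a Laplace-type system. If $Lu=0$, then $\mathbf u=(u,\operatorname{div}u)$ satisfies $P\mathbf u=0$. In particular, $L$ has the unique continuation property.

Conversely, suppose $P(u,h)=0$, and let $e=h-\operatorname{div}u$ be the *defect*. Then $Lu=-(\lambda+\mu)\nabla e$. Substituting this into the second equation gives
$$\mu\Delta e+(\text{terms of order at most one in }e)=0. \tag{5.1}$$

### 5.2. Jets of solutions

Work in coordinates at a point $y$, and use the Euclidean structure $g(y)$ for constant-coefficient operators. Freeze the coefficients and put
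$$L^0=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div},\qquad L^\sharp=(\lambda+2\mu)\Delta-(\lambda+\mu)\nabla\operatorname{div}.$$
Then
$$L^0L^\sharp=\mu(\lambda+2\mu)\Delta^2,\qquad\operatorname{div}L^\sharp=\mu\operatorname{div}\Delta. \tag{5.2}$$
In particular, $L^0$ maps the homogeneous polynomial fields of degree $j+2$ onto those of degree $j$. So the $m$-jets at $y$ satisfying $Lu=O(|x-y|^{m-1})$ form a smooth vector bundle $\mathcal J^m$. Its rank is the dimension of the space of polynomial solutions of $L^0$ of degree at most $m$.

Let $\mathcal P_k(y)$ be the space of pairs $(v,h)$, where $v$ is a vector polynomial and $h$ a scalar polynomial, both harmonic and homogeneous of degree $k$, with $\operatorname{div}v=0$.

**Lemma 5.** (a) *Every element of $\mathcal J^m_y$ is the jet of a solution near $y$. Hence $\mathcal J^m$ has local frames consisting of jets of solutions.*

(b) *The degree-$k$ Taylor terms of those $\mathbf u=(u,\operatorname{div}u)$ with $Lu=0$ and $\mathbf u=O(|x-y|^k)$ form exactly $\mathcal P_k(y)$.*

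*Proof.* (a) Rescale the ball $B(y,\delta)$ to the unit ball. As $\delta\to0$, the rescaled operator $\delta^2L$ converges smoothly to $L^0$, whose Dirichlet problem is invertible by (1.1). Take a basis of the polynomial solutions of $L^0$ of degree at most $m$, and solve the rescaled Dirichlet problems with their boundary values. The solutions converge smoothly to these polynomials. For small $\delta$ their $m$-jets are therefore independent, and they span by the dimension count.

(b) The equations $P\mathbf u=0$ and $\operatorname{div}u=O(|x-y|^k)$ show that the leading term lies in $\mathcal P_k$.

Conversely, let $(v,h)\in\mathcal P_k$. Since $L^0v=0$, part (a) gives a solution with leading term $(v,h')$ for some harmonic $h'$. The operator $\partial_1$ maps harmonic polynomials onto harmonic polynomials, and $\Delta$ is onto on polynomials. So there is a homogeneous field $w$ of degree $k+3$ with $\Delta^2w=0$ and $\mu\operatorname{div}\Delta w=h-h'$. By (5.2) and (a), there is a solution $L^\sharp w+O(|x-y|^{k+2})$. Adding it to the first solution gives the leading term $(v,h)$. ∎

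### 5.3. Boundary jets

For static elasticity the next lemma is essentially in [NU2, TL]. We include a proof that covers our hypotheses, using oscillating solutions as in [KV]. Write $\delta\lambda=\lambda_1-\lambda_2$, and similarly $\delta\mu$ and $\delta q$.

**Lemma 6.** *Under the hypotheses of Theorem 1, $\delta\lambda,\delta\mu,\delta q$ vanish to infinite order on $\Gamma$.*

*Proof.* If $L_ju_j=0$ and both boundary values are supported in $\Gamma$, Green's formula gives
$$\int_M\delta\lambda\operatorname{div}u_1\operatorname{div}\bar u_2+2\delta\mu\,\langle\varepsilon(u_1),\varepsilon(\bar u_2)\rangle-\delta q\,\langle u_1,\bar u_2\rangle=0, \tag{5.3}$$
where the brackets are bilinear. Use boundary normal coordinates in $\Gamma$. Fix a constant covector $\xi'\ne0$ and a real cutoff $\chi(x')$, and put $\kappa(x')=|\xi'|_g$.

A *profile* is a function $W(x',z)$ equal to $e^{-\kappa z}$ times a polynomial in $z$ whose coefficients are smooth and supported in $\operatorname{supp}\chi$. Apply $\tau^{-2}L_j$ to $e^{i\tau x'\cdot\xi'}W(x',\tau x_n)$ and expand in powers of $\tau^{-1}$. Every term preserves profiles. The leading term is $L^0_j$, frozen at $(x',0)$, with derivatives $(i\xi',\partial_z)$. It is onto on profiles by (5.2), because $\partial_z^2-\kappa^2$ is.

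Thus every profile annihilated by $L_j^0$ is the leading term of an approximate solution of arbitrarily high order. Cut off in $x_n$ and remove the error by solving a Dirichlet problem. This gives an exact solution with boundary value supported in $\Gamma$.

Suppose inductively that
$$\delta\lambda=a(x')x_n^k+O(x_n^{k+1}),\qquad\delta\mu=b(x')x_n^k+O(x_n^{k+1}),$$
and, if $k\ge2$, that $\delta q=c(x')x_n^{k-2}+O(x_n^{k-1})$. For $k<2$, omit the term containing $c$ below.

Let $\zeta$ be the vector dual to $(i\xi',-\kappa)$. For both operators use the profile $\chi ve^{-\kappa z}$, where $v=\zeta/|\zeta|$. If $n\ge3$, also use a real unit tangent field $v$ annihilated by $\xi'$. These profiles have zero leading divergence, and $|\operatorname{sym}(\zeta\otimes v)|^2$ equals $2\kappa^2$ and $\kappa^2$ respectively. Multiply (5.3) by $\tau^{k-1}$ and let $\tau\to\infty$. Since $\chi$ is arbitrary,
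$$2l\kappa^2b\int_0^\infty z^ke^{-2\kappa z}dz=c\int_0^\infty z^{k-2}e^{-2\kappa z}dz$$
for $l=2$, and also for $l=1$ if $n\ge3$. If $n=2$, then $c=0$ by hypothesis. In all cases $b=c=0$.

Finally use the profiles $L_j^\sharp(\chi ze^{-\kappa z}\partial_n)$. By (5.2) they are annihilated by $L_j^0$ and have leading divergence $2\mu_j\kappa^2\chi e^{-\kappa z}$. The same limit gives $a=0$, which completes the induction. ∎

## 6. Rigidity of differential transfers

**Proposition 7.** *Let $L_1,L_2$ satisfy (1.1) on an open set $U$, with $q_1=q_2$ if $n=2$. Let $T$ be a linear differential operator with smooth coefficients that maps local solutions of $L_1$ to solutions of $L_2$. Suppose that, on an open set $E\subset U$, we have $L_1=L_2$ and $Tu=u$ for all local solutions. Then the two coefficient triples agree near each $p\in U\cap\overline E$.*

We may shrink $U$ to a connected coordinate neighbourhood of $p$.

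### 6.1. Proof for $n\ge3$

Put $\mathbf T\mathbf u=(Tu,\operatorname{div}Tu)$. Say that $\mathbf T$ has *order at most $k$* if, for all $y$ and all local solutions, $\mathbf T\mathbf u(y)$ depends only on the $k$-jet of $\mathbf u$ at $y$. This holds for some $k$.

**Step 1: reduction to order zero.** Suppose $k\ge1$. The $k$-jets of the fields $\mathbf u$ form the image $\mathcal B^k$ of $\mathcal J^{k+1}$ under a smooth bundle map. By Lemma 5 this image has constant rank, so it is a smooth bundle. Its intersection with the homogeneous jets of degree $k$ is $\mathcal P_k$.

The operator $\mathbf T$ is a smooth bundle map on $\mathcal B^k$. Let $a$ be its restriction to $\mathcal P_k$. Choose a smooth projection $\pi$ from the homogeneous jets of degree $k$ onto $\mathcal P_k$. The maps $\mathbf T$ and $a\circ\pi$ agree on $\mathcal P_k$, so they have a common smooth extension to all $k$-jets. Thus $\mathbf T\mathbf u=\mathcal D\mathbf u$ for an operator $\mathcal D$ of order $k$ whose top coefficients depend linearly on $a$.

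Write the systems of §5.1 as $P_j=\Delta_0+P_j'$, where $\Delta_0=g^{il}\partial_i\partial_l$. For every solution,
$$0=P_2\mathcal D\mathbf u=\big([\Delta_0,\mathcal D]+P_2'\mathcal D-\mathcal DP_1'\big)\mathbf u .$$
The operator on the right has order at most $k+1$, and its terms of that order involve only the top coefficients of $\mathcal D$. Evaluate at $y$ on a solution with leading term $\Pi\in\mathcal P_{k+1}(y)$. In a local trivialization of $\mathcal P_k$ we obtain
$$2g^{il}(\partial_ia)(\partial_l\Pi)+(\mathcal Aa)(\Pi)=0\qquad\text{for all }\Pi\in\mathcal P_{k+1}, \tag{6.1}$$
where $\mathcal A$ is a smooth linear bundle map.

We check that (6.1) is of finite type. In orthonormal coordinates at $y$, let $R=\mathbb C[\xi]/(\xi\cdot\xi)$. This is an integral domain because $n\ge3$. The duality between polynomials and constant-coefficient operators identifies
$$\bigoplus_k\mathcal P_k^*\otimes\mathbb C=(R^n/R\xi)\oplus R .$$
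On each component of $a$, the symbol of (6.1) at $\zeta\in\mathbb C^n\setminus0$ is multiplication by $2\zeta\cdot\xi$. This is injective on $R$.

For the other summand, suppose $(\zeta\cdot\xi)f=h\xi$ with $f\in R^n$ and $h\in R$. On the hyperplane $\zeta\cdot\xi=0$, the quadric $\xi\cdot\xi$ restricts to a nonzero polynomial, which divides every $h\xi_j$. The hyperplane has dimension at least two, so the restricted $\xi_j$ have no common factor. The quadric therefore divides $h$ on the hyperplane. Hence $h=(\zeta\cdot\xi)h'$ in $R$, and $f=h'\xi$. So the symbol is injective.

On $E$ we have $a=0$, since $k\ge1$. By (S3), $a=0$ on $U$, so $\mathbf T$ has order at most $k-1$. By induction it has order zero.

**Step 2: $T$ is scalar.** We now have $Tu=\alpha u+\beta\operatorname{div}u$ on solutions, for an endomorphism field $\alpha$ and a vector field $\beta$. Take a solution with leading term $(v,h)\in\mathcal P_1(y)$. Here $v$ is an arbitrary trace-free matrix and $h$ an arbitrary linear form. Since $\mathbf T$ has order zero,
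$$0=\operatorname{div}Tu(y)=\operatorname{tr}(\alpha v)+h(\beta).$$
So $\beta=0$ and $\alpha$ is scalar. It equals $1$ on $E$, and after shrinking $U$ it is positive.

**Step 3: the coefficients.** By Lemma 5(a), $L_2\circ\alpha$ annihilates every 2-jet annihilated by $L_1$. So $L_2\circ\alpha=BL_1$ for an endomorphism field $B$. Apply the principal symbols at $\xi$ to vectors orthogonal to $\xi$. This gives $B=\alpha\kappa\,\mathrm{Id}$ with $\kappa=\mu_2/\mu_1$. The rest of the principal symbol then gives $\lambda_2=\kappa\lambda_1$.

The operator $\alpha L_2\alpha=\alpha^2\kappa L_1$ is formally self-adjoint. Hence $\gamma=\alpha^2\kappa$ commutes with $L_1$. Up to a constant factor, the symbol of $[L_1,\gamma]$ at $\xi=d\gamma$ acts on vectors orthogonal to $d\gamma$ as $\mu_1|d\gamma|^2$. So $\gamma$ is constant, and it equals $1$ on $E$. With $\vartheta=1/\alpha$ we get
$$L_2=\vartheta L_1\vartheta,\qquad(\lambda_2,\mu_2)=\vartheta^2(\lambda_1,\mu_1).$$
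Write $\vartheta_i=\nabla_i\vartheta$. Expanding the operator identity gives, for every vector field $u$,
$$\frac{q_2-\vartheta^2q_1}{\vartheta}\,u_i=(\lambda_1-\mu_1)\big(\vartheta^k\nabla_iu_k-\vartheta_i\operatorname{div}u\big)+\big(\nabla_i(\lambda_1\vartheta_k)+\nabla_k(\mu_1\vartheta_i)\big)u^k+\operatorname{div}(\mu_1\nabla\vartheta)\,u_i .$$

Taking $u=0$ and $\nabla u=\mathrm{Id}$ at a point gives $(\lambda_1-\mu_1)d\vartheta=0$. Put $w=\mu_1d\vartheta=\lambda_1d\vartheta$. The remaining terms show that $\nabla_iw_k+\nabla_kw_i$ is a multiple of $g_{ik}$.

This conformal Killing equation is of finite type, because $\operatorname{sym}(\zeta\otimes w)$ has rank at most $2<n$. Since $w=0$ on $E$, (S3) gives $w=0$ on $U$. Hence $\vartheta=1$, and the triples agree. ∎

### 6.2. Proof for $n=2$

**Step 1: a first-order system.** Take isothermal coordinates, $g=e^{2\phi}|dz|^2$. Regard $u$ as the complex function $u^1+iu^2$, and put $D=\partial u+2\phi_zu$. Then $\operatorname{div}u=D+\bar D$, and
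$$\langle\sigma(u),\varepsilon(u)\rangle=(\lambda+\mu)(D+\bar D)^2+4\mu|\bar\partial u|^2 .$$
So the equation $Lu=0$, written as an Euler–Lagrange equation, is
$$\bar\partial\big((\lambda+\mu)(D+\bar D)\big)+2e^{-2\phi}\partial(e^{2\phi}\mu\bar\partial u)+\tfrac12qe^{2\phi}u=0 .$$
With $\Theta=(\lambda+3\mu)D+(\lambda+\mu)\bar D+2\mu_zu$, this becomes
$$\bar\partial\Theta=2\mu_{\bar z}D+cu,\qquad c=2\mu_{z\bar z}+4\mu\phi_{z\bar z}-\tfrac12qe^{2\phi}.$$
Moreover $D=a(\Theta-2\mu_zu)+b\,\overline{(\Theta-2\mu_zu)}$, where
$$a-b=\frac1{2\mu},\qquad a+b=\frac1{2(\lambda+2\mu)}. \tag{6.2}$$
Hence $V=(\bar u,\Theta)^T$ satisfies $\bar\partial V=AV+B\bar V$, with
$$A=\begin{pmatrix}-2a\mu_{\bar z}-2\phi_{\bar z}&b\\-4b\mu_{\bar z}^2&2a\mu_{\bar z}\end{pmatrix},\qquad B=\begin{pmatrix}-2b\mu_z&a\\c-4a|\mu_z|^2&2b\mu_{\bar z}\end{pmatrix}.$$

By induction, this system expresses the $k$-jet of $V$ real-linearly through $V,\partial V,\dots,\partial^kV$. For $l\ge1$, the difference $\bar\partial\partial^lV-A\partial^lV$ involves only $V,\dots,\partial^{l-1}V$ and their conjugates.

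The values $V,\dots,\partial^kV$ at a point can be prescribed freely. Indeed, together with $\partial^{k+1}\bar u$ they are $4(k+1)+2$ real numbers that determine the $(k+1)$-jet of $u$. The rank of $\mathcal J^{k+1}$ is also $4(k+1)+2$, so Lemma 5(a) applies.

**Step 2: reduction to order zero.** Let $V_1$ correspond to $(L_1,u)$ and $V_2$ to $(L_2,Tu)$. For some $k$ and smooth complex matrices $\Phi_l,\Psi_l$,
$$V_2=\sum_{l\le k}\big(\Phi_l\,\partial^lV_1+\Psi_l\,\overline{\partial^lV_1}\big).$$
Insert this into $\bar\partial V_2=A_2V_2+B_2\bar V_2$. The coefficient of $\overline{\partial^{k+1}V_1}$ gives $\Psi_k=0$. The coefficient of $\partial^kV_1$ then gives
$$\bar\partial\Phi_k=A_2\Phi_k-\Phi_kA_1 .$$
If $k\ge1$, then $\Phi_k=0$ on $E$, hence on $U$ by (S2). We may therefore take $k=0$. Thus $V_2=\Phi V_1$, where $\Phi=I$ on $E$ and
$$\bar\partial\Phi=A_2\Phi-\Phi A_1,\qquad\Phi B_1=B_2\bar\Phi. \tag{6.3}$$

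**Step 3: the coefficients.** Put $h=(\Phi-I,\ \delta\mu,\ \partial\delta\mu)$. The second equation in (6.3) gives $|B_1-B_2|\le C|h|$ locally. Its $(1,2)$ entry and (6.2) give
$$|a_1-a_2|+|b_1-b_2|\le C|h|,$$
and hence $|A_1-A_2|\le C|h|$. Its $(2,1)$ entry, together with $q_1=q_2$, gives $|\bar\partial\partial\delta\mu|\le C|h|$. Since $\delta\mu$ is real, $|\bar\partial\delta\mu|=|\partial\delta\mu|$.

With the first equation in (6.3), these bounds give $|\bar\partial h|\le C|h|$. Since $h=0$ on $E$, (S2) gives $h=0$ on $U$. So $\mu_1=\mu_2$, $a_1=a_2$ and $b_1=b_2$. By (6.2), $\lambda_1=\lambda_2$. ∎

## 7. Proof of Theorem 1

**A common cap.** Extend $g$ and the first triple smoothly across a small part of $\Gamma$. By Lemma 6, the same exterior values extend the second triple smoothly. Push a compact part of this portion of $\Gamma$ slightly outward, obtaining a smooth manifold $M'\supset M$. If the deformation is small, both Dirichlet problems on $M'$ are invertible, since their pullbacks to $M$ are small perturbations of the original problems.

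Let $G_j(x,y)$ be the Dirichlet Green kernels on $M'$. They are fundamental solutions of $L_j$ in each variable. In the interior they are kernels of pseudodifferential operators, so they and their derivatives are tempered.

Let $f$ be smooth and compactly supported in the open cap, and solve $L_1u_1=f$ on $M'$ with zero boundary values. The trace of $u_1$ on $\partial M$ is supported in $\Gamma$. Inside $M$, replace $u_1$ by the $L_2$-solution with the same trace. The tractions agree on $\Gamma$, so the result is the weak Dirichlet solution of $L_2u_2=f$. Hence $G_1=G_2$ when both variables lie in the cap.

**The matched region.** Fix a ball in the cap. Let $\mathcal E$ be the largest connected open subset of the interior of $M'$ that contains this ball and on which the triples agree. Unique continuation, first in $x$ and then in $y$, gives $G_1=G_2$ on $\mathcal E\times\mathcal E$.

Suppose that $\mathcal E$ is not the whole interior. Then in some interior chart $O$ there is a ball $E\Subset O$ with $E\subset\mathcal E$ and with a boundary point $p\notin\mathcal E$. Off the diagonal, define
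$$F=G_1\ \text{ on }O\times E,\qquad F=G_2\ \text{ on }E\times O .$$
The two definitions agree on the overlap. The kernel $F$ solves $L_1$ in $x$ and $L_2$ in $y$.

**Continuation.** Apply $u\mapsto(u,\operatorname{div}u)$ in both variables. This gives a bisolution for the systems $P_1,P_2$ of §5.1, tempered over $E$. Theorem 2 extends it to a tempered bisolution on $U^2\setminus\mathrm{diag}$, for a ball $U\ni p$.

By (5.1), its defect in either variable is again a bisolution for a pair of Laplace-type systems. Both defects vanish on an open set, so they vanish on the connected set $U^2\setminus\mathrm{diag}$. The displacement block of the extension, still denoted $F$, therefore solves $L_1$ in $x$ and $L_2$ in $y$. After shrinking $U$, it satisfies $|F(x,y)|\le C|x-y|^{-m}$ with an integer $m\geq0$.

**The transfer.** For a solution $u$ of $L_1$ near $y\in U$, set
$$Tu(y)=\int\big\langle F(x,y),L_1(\chi u)(x)\big\rangle_x\,dV_g(x).$$
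Here $\chi\in C_c^\infty(U)$ is supported in the domain of $u$ and equals $1$ near $y$, so the integrand vanishes near $x=y$. This map has the following properties.

* It is independent of $\chi$, because $L_1$ is formally self-adjoint and $L_1F(\cdot,y)=0$ away from $y$.
* $Tu$ is smooth and satisfies $L_2Tu=0$.
* $Tu=u$ on $U\cap E$, because $F(\cdot,y)=G_1(\cdot,y)$ for $y\in U\cap E$.
* $Tu(y)$ depends only on the $(m+2)$-jet of $u$ at $y$. Indeed, if that jet vanishes, a cutoff at scale $\delta$ gives $Tu(y)=O(\delta^{n+1})$, and $\delta$ is arbitrary.

By Lemma 5(a), $T$ is given by a smooth bundle map on $\mathcal J^{m+2}$. Extend this map to all jets. Then $T$ is a differential operator satisfying the hypotheses of Proposition 7, with $U\cap E$ in place of $E$.

The triples therefore agree near $p$, which contradicts $p\notin\mathcal E$. So they agree on the interior of $M'$, and by continuity on $M$. ∎
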